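\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\etw}{\varepsilon_{\mathrm{tw}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[Optimal stability of Laguerre cells]{Optimal stability of Laguerre cells, uniformly in the number of cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal rate at which the Laguerre cells of a semi-discrete optimal transport problem change in measure when the target masses are perturbed by $\delta$ in $\ell^1$. For $N$ cells, Bansil and Kitagawa bounded the total symmetric difference by $4N\delta$. We first show that the best constant is $N-1$. We then remove $N$: for any twisted $C^2$ cost and any density bounded above and below on a Lipschitz domain, the mass that changes cells, weighted by the distance between its old and new destinations, is at most $C\delta\log(1/\delta)$. For the quadratic cost and a Dini continuous density on a convex domain the bound is $C\delta\sqrt{\log(1/\delta)}$, and it is $C\delta$ if the distance is squared. We show by examples that all three rates are optimal. In particular, Brenier maps from such densities onto arbitrary bounded targets are $\frac12$-H\"older from total variation to $L^2$. We also obtain Lipschitz stability of the cells in Hausdorff distance under Loeper's condition.
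\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Semi-discrete optimal transport}

Let $\mu$ be an absolutely continuous probability measure on a compact set $X\subset\R^n$, $n\geq2$, and let $Y=\{y_1,\dots,y_N\}\subset\R^n$, $N\geq 2$. We consider cost functions $c:X\times Y\to\R$ with
\begin{align}
&c(\cdot,y_i)\in C^2(X)\quad\text{for all }i,\label{Reg}\tag{Reg}\\
&\etw:=\min_{x\in X}\min_{i\neq j}|\nabla_xc(x,y_i)-\nabla_xc(x,y_j)|>0.\label{Twist}\tag{Twist}
\end{align}
A vector $\psi=(\psi^1,\dots,\psi^N)$ determines a potential and its \emph{Laguerre cells},
\[
\psi^{c^*}(x):=\max_i(-c(x,y_i)-\psi^i),\qquad
\Lag_i(\psi):=\{x\in X\mid -c(x,y_i)-\psi^i=\psi^{c^*}(x)\}.
\]
By \eqref{Twist}, distinct cells overlap in Lebesgue null sets. Write $G^i(\psi):=\mu(\Lag_i(\psi))$, and let $T_\psi(x):=y_i$ for the least $i$ with $x\in\Lag_i(\psi)$. Then $T_\psi$ minimizes $\int_Xc(x,T(x))\,d\mu$ among the maps pushing $\mu$ forward to the measure with mass $G^i(\psi)$ at $y_i$. Every probability measure on $Y$ arises in this way (see \cite[Chapters 5 and 10]{Villani}).

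Throughout the paper we compare two vectors $\psi_1,\psi_2\in\R^N$, and write
\[
\lambda_l:=G(\psi_l),\qquad \varphi_l:=\psi_l^{c^*},\qquad T_l:=T_{\psi_l},\qquad \delta:=\norm{\lambda_1-\lambda_2}_1 .
\]
With $\Delta_\mu(A,B):=\mu(A\setminus B)+\mu(B\setminus A)$, the main theorem of Bansil and Kitagawa \cite[Theorem 1.3]{BK} is the estimate
\begin{equation}\label{eqn: BK}
\sum_{i=1}^N\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\leq4N\delta .
\end{equation}
This carries no information once $\delta\geq\frac1{2N}$, for instance when a single atom of a uniform discrete measure is moved. Nor does it survive the passage to general targets. Our aim is to find the optimal estimates that do not involve $N$.

\subsection{Statement of results}

We always assume \eqref{Reg} and \eqref{Twist}. With no further hypotheses, the sharp form of \eqref{eqn: BK} is elementary.

\begin{thm}\label{thm: constant}
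For each $i$, the sets $\Lag_i(\psi_1)\setminus\Lag_i(\psi_2)$ and $\Lag_i(\psi_2)\setminus\Lag_i(\psi_1)$ have $\mu$-measure at most $\delta/2$, and
\[
\sum_{i=1}^N\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\leq(N-1)\delta .
\]
The constant $N-1$ is optimal for every $N$.
\end{thm}

To go further, one must take into account how far apart the old and new destinations of a point are.

\begin{defin}
For $1\leq p<\infty$, the \emph{weighted symmetric difference} of the two diagrams is
\begin{align*}
D_p=D_p(\psi_1,\psi_2)&:=\sum_{i\neq j}\int_{\Lag_i(\psi_1)\cap\Lag_j(\psi_2)}|\nabla_xc(x,y_i)-\nabla_xc(x,y_j)|^p\,d\mu\\
&\phantom{:}=\int_X|\nabla\varphi_1-\nabla\varphi_2|^p\,d\mu .
\end{align*}
\end{defin}

For the cost $c(x,y)=-\inner xy$, which is equivalent to the quadratic cost, we have $D_p=\norm{T_1-T_2}_{L^p(\mu)}^p$. For every cost,
\begin{equation}\label{eqn: unweighted}
\sum_{i=1}^N\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))=2\mu(\{T_1\neq T_2\})\leq2\etw^{-p}D_p .
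\end{equation}

\begin{defin}
We call $\mu=\rho\,dx$ \emph{nondegenerate} if $X$ is the closure of a bounded, connected Lipschitz domain and $0<\rho_{\min}\leq\rho\leq\rho_{\max}<\infty$ on $X$. In this case $C$ denotes constants that depend only on $n$, $X$, $\rho_{\min}$, $\rho_{\max}$, an upper bound for $\max_i\norm{c(\cdot,y_i)}_{C^2(X)}$, and the exponent $p$ where it appears. They do not depend on $N$, on $\etw$, or on the masses.
\end{defin}

From now on we suppose $\delta>0$, and put
\[
\lambda_*:=\max\Big(\delta,\ \min_i\lambda_1^i,\ \min_i\lambda_2^i\Big),\qquad L:=2+\log\frac1{\lambda_*}.
\]
Thus $1\leq L\leq2+\log(1/\delta)$. Our two main theorems are the following.

\begin{thm}\label{thm: general}
If $\mu$ is nondegenerate, then $D_p\leq C\delta L$ for $1\leq p<\infty$. In particular,
\[
\sum_{i=1}^N\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\leq\frac{CL}{\etw}\,\delta .
\]
\end{thm}

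\begin{thm}\label{thm: quadratic}
Suppose that $c(x,y)=-\inner xy$, $X$ is convex, $\mu$ is nondegenerate, and the modulus of continuity $\omega$ of $\rho$ satisfies $\int_0^1\omega(t)\frac{dt}t<\infty$. Then, with $C$ depending also on this integral,
\[
D_p\leq C\delta L^{1-\frac p2}\quad(1\leq p\leq2),\qquad\qquad D_p\leq C\delta\quad(2\leq p<\infty).
\]
In particular,
\[
\sum_{i=1}^N\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\leq C\min\Big(\frac{\sqrt L}{\etw},\frac1{\etw^2}\Big)\,\delta .
\]
\end{thm}

In a typical discretization, $\etw$ is of order $N^{-1/n}$ and the masses are bounded below by a power of $1/N$. The factor $4N$ in \eqref{eqn: BK} is then replaced by a multiple of $N^{1/n}\log N$, respectively $N^{1/n}\sqrt{\log N}$.

One might hope for the Lipschitz bound $D_1\leq C\delta$. This is false even for Lebesgue measure on a cube, and none of the powers of $L$ above can be lowered.

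\begin{thm}\label{thm: sharp}
Let $X=[0,1]^n$, $c(x,y)=-\inner xy$ and $1\leq p<\infty$. There is $\kappa>0$ such that, for every sufficiently small $\delta_0>0$, each of the following four inequalities holds for some finite set $Y\subset\overline{B_2(0)}$ and some $\psi_1,\psi_2$ with $\delta\leq\delta_0$.
\begin{enumerate}
\item With $\mu$ equal to Lebesgue measure on $X$,
\[
D_p\geq\kappa\delta_0\big(\log\tfrac1{\delta_0}\big)^{\max(0,1-\frac p2)},\qquad
\sum_i\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\geq\frac{\kappa\delta_0}{\etw}\sqrt{\log\tfrac1{\delta_0}} .
\]
\item With a suitable nondegenerate $\mu$ (one for each inequality, independent of $\delta_0$),
\[
D_p\geq\kappa\delta_0\log\tfrac1{\delta_0},\qquad
\sum_i\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\geq\frac{\kappa\delta_0}{\etw}\log\tfrac1{\delta_0} .
\]
\end{enumerate}
\end{thm}

The bounds on $D_p$ involve neither $N$ nor $\etw$, so they pass to arbitrary targets.

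\begin{cor}\label{cor: Brenier}
Let $\nu_1\neq\nu_2$ be probability measures on the closed unit ball, let $T_1,T_2$ be the Brenier maps from $\mu$ to them, and let $\delta=|\nu_1-\nu_2|(\R^n)$. If $\mu$ is nondegenerate, then $\norm{T_1-T_2}_{L^1(\mu)}\leq C\delta(2+\log\frac1\delta)$. If $\mu$ is as in Theorem \ref{thm: quadratic}, then
\[
\norm{T_1-T_2}_{L^1(\mu)}\leq C\delta\sqrt{2+\log\tfrac1\delta},\qquad\norm{T_1-T_2}_{L^2(\mu)}\leq C\sqrt\delta .
\]
\end{cor}

Our proof also gives estimates for the dual vectors and for the Hausdorff distance $d_\Ha$. Following \cite{Loeper,BK}, we say $c$ satisfies \emph{Loeper's condition} if for each $i$ there is a $C^2$ diffeomorphism $\exp_i^c$ from a convex set onto $X$ such that all the functions $c(\exp_i^c(\cdot),y_i)-c(\exp_i^c(\cdot),y_k)$ have convex sublevel sets.

\begin{cor}\label{cor: Hausdorff}
Suppose $\mu$ is nondegenerate and no cell of $\psi_1$ or $\psi_2$ is empty.
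\begin{enumerate}
\item There is $a\in\R$ with $|\psi_1^i-\psi_2^i-a|\leq C\delta\max(\lambda_1^i,\lambda_2^i,\delta)^{\frac1n-1}$ for all $i$.
\item If $c$ satisfies Loeper's condition and $\delta\leq\max(\lambda_1^i,\lambda_2^i)$, then
\[
d_\Ha(\Lag_i(\psi_1),\Lag_i(\psi_2))\leq\frac{C\delta}{\etw\max(\lambda_1^i,\lambda_2^i)\,\lambda_*^{1-1/n}},
\]
where $C$ depends also on the Lipschitz constants of $\exp_i^c$ and its inverse.
\end{enumerate}
\end{cor}

For nondegenerate $\mu$, this removes the powers of $N$ from \cite[Theorem 1.10 and Corollary 1.11]{BK}. (Those results use $\ell^2$ norms, and also cover degenerate densities that satisfy a Poincar\'e--Wirtinger inequality.) It also raises the Hausdorff exponent from $\frac1n$ to $1$, which \cite[Remark 5.1]{BK} achieved for the inner product cost and left open in general.

\begin{rmk}
Two questions are not settled here: whether Theorem \ref{thm: quadratic} extends to other costs, and what the best power of $\etw$ is in its logarithm-free bound $C\etw^{-2}\delta$.
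\end{rmk}

\subsection{Outline of the paper}

In Section \ref{sec: exchange} we prove Theorem \ref{thm: constant} and reduce the other estimates to the case of ordered dual vectors. Section \ref{sec: chords} derives an energy inequality from one-dimensional Legendre transforms. In Section \ref{sec: general} we use it to show that each dyadic band of values of $\varphi_2-\varphi_1$ contributes at most $C\delta$ to $D_1$, which gives Theorem \ref{thm: general}. Section \ref{sec: quadratic} adds an estimate that couples all the bands, and proves Theorem \ref{thm: quadratic} and Corollary \ref{cor: Brenier}. The examples for Theorem \ref{thm: sharp} are in Section \ref{sec: sharp}, and Corollary \ref{cor: Hausdorff} is proved in Section \ref{sec: Hausdorff}.

\subsection{Literature analysis}

Later stability estimates for semi-discrete maps, such as those in \cite{SGK,DNP}, have constants that depend on the configuration $Y$. For the quadratic cost and arbitrary bounded targets, M\'erigot, Delalande and Chazal \cite{MDC} bounded $\norm{T_1-T_2}_{L^2(\mu)}$ by $C\delta^{1/5}$. Most subsequent work uses Wasserstein distances. The bound $CW_1^{1/6}$ of \cite{DM,LM} was improved to $CW_1^{1/4}$ by M\'erigot \cite{Merigot} (see also \cite{WW}). The sharp bound $CW_2^{1/3}$ for uniform sources on convex bodies is in \cite{OpenAI,LetrouitManole}. Inserting $W_1\leq C\delta$ and $W_2\leq C\sqrt\delta$ in these results gives at best $C\delta^{1/4}$, whereas Corollary \ref{cor: Brenier} gives the optimal $C\delta^{1/2}$.

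More is known for regular targets. Lipschitz estimates between nondegenerate H\"older densities are proved in \cite{CDK}, and the contamination of a regular target by a point mass is studied in \cite{GSWA}. The infinitesimal version of a bound on $D_1$ is an $L^1$ bound for the gradient of the Green's function of a linearized Monge--Amp\`ere operator. When the Hessian determinant is bounded above and below, such a bound is proved in \cite{CGLWZ} by summing over dyadic level bands. We use the same decomposition, which goes back to the theory of elliptic equations with measure data \cite{BG}. In our setting there is no control on the determinant or on the shape of sections, and the contributions of the bands need not be summable.

Comparing convex functions by restricting them to lines is an idea from \cite{DM}. The proof of Theorem \ref{thm: constant} makes explicit the ordering of the acyclic exchange digraph of \cite{BK}. Nested polygons resembling those of Section \ref{subsec: polygons} occur in the study of convex layers of planar point sets \cite{CJK}.

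\section{The exchange of mass between Laguerre cells}\label{sec: exchange}

In this section $\mu$ is only assumed absolutely continuous. Here and below we write
\[
u:=\varphi_2-\varphi_1,\qquad v:=\psi_1-\psi_2 ,
\]
and also regard $v$ as the function $y_i\mapsto v^i$ on $Y$. If $x\in\Lag_i(\psi_1)$, then $\varphi_2(x)\geq-c(x,y_i)-\psi_2^i=\varphi_1(x)+v^i$. Together with the symmetric inequality, this gives
\begin{equation}\label{eqn: sandwich}
v^i\leq u(x)\leq v^j\qquad\text{for }x\in\Lag_i(\psi_1)\cap\Lag_j(\psi_2).
\end{equation}
Also, for every $\zeta:Y\to\R$,
\begin{equation}\label{eqn: test}
\Big|\int_X(\zeta(T_2)-\zeta(T_1))\,d\mu\Big|=\Big|\sum_i\zeta(y_i)(\lambda_2^i-\lambda_1^i)\Big|\leq\frac\delta2(\max\zeta-\min\zeta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: constant}]
Relabel so that $v^1\leq\dots\leq v^N$, and let $m_{ij}:=\mu(\Lag_i(\psi_1)\cap\Lag_j(\psi_2))$. If $j<i$ and $x$ lies in this intersection, then \eqref{eqn: sandwich} forces $u(x)=v^j$, so $x$ also lies in $\Lag_j(\psi_1)$. Hence $m_{ij}=0$ for $j<i$. For $1\leq k\leq N-1$ it follows that
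\[
\sum_{i\leq k<j}m_{ij}=\sum_{i\leq k}(\lambda_1^i-\lambda_2^i)\leq\frac\delta2 .
\]
The left side includes all the mass leaving the $k$th cell and all the mass entering the $(k+1)$st. No mass leaves the last cell or enters the first, so the first claim follows. Summing over $k$ gives $2\sum_{i\neq j}m_{ij}\leq(N-1)\delta$, which is the second.

For optimality, as in \cite[Remark 2.7]{BK}, take Lebesgue measure on $[0,1]^n$, $c=-\inner xy$, $y_i=\frac iNe_1$ and equal masses. Transferring mass $t<\frac1N$ from $y_1$ to $y_N$ shifts each of the $N-1$ interfaces by $t$, and equality holds.
\end{proof}

\begin{lem}\label{lem: reduction}
Add a constant to all entries of $\psi_2$ so that $0$ is a $\mu$-median of $u$, and let $\psi_0^i:=\min(\psi_1^i,\psi_2^i)$. Then $D_p(\psi_1,\psi_2)=D_p(\psi_1,\psi_0)+D_p(\psi_2,\psi_0)$, and for $l=1,2$,
\[
\mu(\{\psi_0^{c^*}=\varphi_l\})\geq\tfrac12,\qquad\norm{G(\psi_0)-\lambda_l}_1\leq\delta,\qquad\lambda_*\leq2\max(\delta,\min_i\lambda_l^i).
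\]
\end{lem}

\begin{proof}
We have $\psi_0^{c^*}=\max(\varphi_1,\varphi_2)=\varphi_1+u_+=\varphi_2+u_-$. This gives the identity and the first inequality. If $\psi_0^i=\psi_l^i$, then $\Lag_i(\psi_0)\subset\Lag_i(\psi_l)$. Thus $G^i(\psi_0)\leq\max(\lambda_1^i,\lambda_2^i)$ for every $i$, and
\[
\norm{G(\psi_0)-\lambda_1}_1=2\sum_i(G^i(\psi_0)-\lambda_1^i)_+\leq2\sum_i(\lambda_2^i-\lambda_1^i)_+=\delta .
\]
The case $l=2$ is the same. The last inequality follows from $|\min_i\lambda_1^i-\min_i\lambda_2^i|\leq\delta$.
\end{proof}

To bound $D_p$ we may therefore replace $(\psi_1,\psi_2)$ by $(\psi_l,\psi_0)$, keeping the original values of $\delta$, $\lambda_*$ and $L$. This leads to the following definition.

\begin{defin}
Given $\delta$ and $\lambda_*$, the pair $(\psi_1,\psi_2)$ is \emph{reduced} if
\[
v\geq0,\qquad\mu(\{u=0\})\geq\tfrac12,\qquad\norm{\lambda_1-\lambda_2}_1\leq\delta,\qquad\lambda_*\leq2\max(\delta,\min_i\lambda_1^i).
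\]
\end{defin}

For a reduced pair we have $u\geq0$, and \eqref{eqn: sandwich} and \eqref{eqn: test} remain valid.

\section{Energy estimates along chords}\label{sec: chords}

In Sections \ref{sec: chords}--\ref{sec: quadratic} we assume that $\mu$ is nondegenerate and $(\psi_1,\psi_2)$ is reduced. Replacing $c$ by $(c-C_1|x|^2)/C_2$ and $\psi_l$ by $\psi_l/C_2$ leaves the cells unchanged, and divides $u$ and $v$ by $C_2$. Hence we may also assume that
\begin{equation}\label{eqn: normalization}
-c(\cdot,y_i)\text{ is convex and $1$-Lipschitz on every segment contained in }X.
\end{equation}
The same is then true of $\varphi_1$ and $\varphi_2$.

We begin with a lemma in one variable.

\begin{lem}\label{lem: 1D}
Let $f_1,f_2$ be convex and $1$-Lipschitz on $I=[\alpha,\beta]$, and let $f:=f_2-f_1$. For $y\in[-1,1]$ put $f_l^*(y):=\max_{x\in I}(xy-f_l(x))$ and $w:=f_1^*-f_2^*$. Then $\min f\leq w\leq\max f$. If $\theta\geq0$ is a bounded Borel function on $\R$ with primitive $\Theta$, then
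\begin{align}
\int_I\theta(f)|f'|\,dx&\leq\int_{-1}^1\theta(w)|w'|\,dy,\label{eqn: variation}\\
\int_{-1}^1\theta(w)|w'|^2\,dy&=\int_I\big(\Theta(w(f_2'))-\Theta(w(f_1'))\big)\,dx,\label{eqn: 1D energy}\\
\int_{-1}^1w\,dy&=f(\alpha)+f(\beta)-\frac12\int_I\big(|f_2'|^2-|f_1'|^2\big)\,dx.\label{eqn: 1D mass}
\end{align}
\end{lem}

\begin{proof}
The bounds on $w$ are immediate from the definition, as are $w(-1)=f(\alpha)$ and $w(1)=f(\beta)$. The functions $f_l^*$ are Lipschitz, with $(f_l^*)'(y)=\alpha+|\{x\in I\mid f_l'(x)<y\}|$ for a.e.\ $y$. By Fubini's theorem, every Lipschitz function $\zeta$ on $[-1,1]$ therefore satisfies
\[
\int_I(\zeta(f_2')-\zeta(f_1'))\,dx=\int_{-1}^1\zeta'w'\,dy .
\]
The choice $\zeta=\Theta\circ w$ gives \eqref{eqn: 1D energy}. The choice $\zeta=y^2/2$, followed by an integration by parts, gives \eqref{eqn: 1D mass}.

For \eqref{eqn: variation}, let $\partial f_l(x)$ be the set of slopes in $[-1,1]$ of lines supporting $f_l$ on $I$ at $x$. These sets are nonempty compact intervals, and $\partial f_l$ has closed graph. So $F:=\{x\mid\partial f_1(x)\cap\partial f_2(x)\neq\emptyset\}$ is closed. It contains $\alpha$ and $\beta$, and $f'=0$ a.e.\ on it. For $x\in F$ choose $y(x)\in\partial f_1(x)\cap\partial f_2(x)$. Then $y(\cdot)$ is nondecreasing and $w(y(x))=f(x)$.

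Let $(a,b)$ be a component of $I\setminus F$. The sets where $\partial f_1(x)$ lies strictly to the left, respectively to the right, of $\partial f_2(x)$ are open and partition $(a,b)$. Hence one of them is empty, and $f$ is monotone on $[a,b]$. Consequently
\[
\int_a^b\theta(f)|f'|\,dx=|\Theta(w(y(b)))-\Theta(w(y(a)))|\leq\int_{y(a)}^{y(b)}\theta(w)|w'|\,dy .
\]
The intervals $(y(a),y(b))$ are disjoint for different components, and we sum over them.
\end{proof}

A \emph{chord} is the closure of a connected component of the intersection of $\interior(X)$ with a line parallel to a coordinate axis. We denote the endpoints of a chord $I$ by $\alpha_I,\beta_I$, and integrate functions of chords according to
\[
\int\Phi(I)\,dI:=\sum_{k=1}^n\int_{e_k^\perp}\ \sum_{I\subset z+\R e_k}\Phi(I)\,d\Ha^{n-1}(z).
\]
Fubini's theorem, and the area formula for the coordinate projections of $\partial X$, give for Borel $g\geq0$
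\begin{equation}\label{eqn: chords}
\int\!\!\int_Ig\,dI=n\int_Xg\,dx,\qquad\int(g(\alpha_I)+g(\beta_I))\,dI\leq2n\int_{\partial X}g\,d\Ha^{n-1}.
\end{equation}
In particular $\int1\,dI\leq C$. Let $w_I$ be the function $w$ of Lemma \ref{lem: 1D} for $f_l=\varphi_l|_I$. Then $0\leq w_I\leq\max_Iu$, and \eqref{eqn: variation} gives
\begin{equation}\label{eqn: gradient}
\int_X\theta(u)|\nabla u|\,dx\leq\int\!\!\int_{-1}^1\theta(w_I)|w_I'|\,dy\,dI .
\end{equation}

\begin{prop}\label{prop: energy}
For every bounded, integrable Borel function $\theta\geq0$,
\[
\int\!\!\int_{-1}^1\theta(w_I)|w_I'|^2\,dy\,dI\leq C\delta\int_\R\theta .
\]
\end{prop}

\begin{proof}
Identify a chord $I$ with an interval. Let $x$ be an interior point at which $f_1$ and $f_2$ are differentiable, and let $T_2(x)=y_j$ and $q=f_2'(x)$. The function $-c(\cdot,y_j)-\psi_2^j$ is convex on $I$ and touches $f_2$ from below at $x$. It therefore lies above the tangent line of $f_2$ at $x$, so that
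\[
qz-f_2^*(q)\leq-c(z,y_j)-\psi_2^j\leq f_1(z)+v^j\qquad\text{for all }z\in I.
\]
This says that $w_I(f_2'(x))\leq v(T_2(x))$. Exchanging the roles of $\psi_1$ and $\psi_2$ gives $w_I(f_1'(x))\geq v(T_1(x))$.

Since $\Theta$ is nondecreasing, \eqref{eqn: 1D energy} and \eqref{eqn: chords} now bound the integral in the statement by
\[
n\int_X\big(\Theta(v(T_2))-\Theta(v(T_1))\big)\,dx .
\]
The integrand is nonnegative by \eqref{eqn: sandwich}, so we may replace $dx$ by $\rho_{\min}^{-1}d\mu$. We conclude by \eqref{eqn: test} with $\zeta=\Theta\circ v$.
\end{proof}

\section{Stability in measure for general costs}\label{sec: general}

We keep the assumptions of Section \ref{sec: chords}, and write $|E|$ for the Lebesgue measure of a set $E$. If $g\geq0$ is Lipschitz and $\mu(\{g=0\})\geq\frac12$, then $|\{g=0\}|\geq1/(2\rho_{\max})$. The Sobolev--Poincar\'e and trace inequalities on the Lipschitz domain $X$ then yield
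\begin{equation}\label{eqn: Sobolev}
\norm g_{L^{n/(n-1)}(X)}+\int_{\partial X}g\,d\Ha^{n-1}\leq C\int_X|\nabla g|\,dx .
\end{equation}
Set $s_{-1}:=0$ and $s_k:=2^k\delta$ for $k\geq0$, and decompose
\[
u=\sum_{k\geq0}u_k,\qquad u_k:=\min(u,s_k)-\min(u,s_{k-1}).
\]
The sum is finite, and \eqref{eqn: Sobolev} applies to each $u_k$.

\begin{prop}\label{prop: bands}
For every $k\geq0$ we have $\int_X|\nabla u_k|\,dx\leq C\delta$.
\end{prop}

\begin{proof}
Call the integral $A_k$, and let $B_k$ be the $dI$-measure of the set of chords with $\max_Iu>s_{k-1}$. Let $\theta$ be the characteristic function of $(s_{k-1},s_k)$. On all other chords $\theta(w_I)$ vanishes. Hence \eqref{eqn: gradient}, the Cauchy--Schwarz inequality and Proposition \ref{prop: energy} give
\[
A_k^2\leq C\delta s_kB_k .
\]
Since $B_0\leq C$, we get $A_0\leq C\delta$.

Now let $k\geq1$. If $\max_Iu>s_{k-1}$, then
\[
\frac{s_k}4\leq\max_Iu_{k-1}\leq u_{k-1}(\alpha_I)+\int_I|u_{k-1}'| .
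\]
Integrating over these chords and using \eqref{eqn: chords} and \eqref{eqn: Sobolev}, we find $s_kB_k\leq CA_{k-1}$. So there is a single constant $C_0$ with $A_0\leq C_0\delta$ and $A_k^2\leq C_0\delta A_{k-1}$ for all $k\geq1$. By induction, $A_k\leq C_0\delta$.
\end{proof}

It remains to count the nonzero bands.

\begin{lem}\label{lem: height}
For all $s>0$, and all $i$ with $\Lag_i(\psi_1)\neq\emptyset$,
\begin{equation}\label{eqn: height}
|\{u>s\}|\leq C\Big(\frac\delta s\Big)^{\frac n{n-1}},\qquad v^i\leq C\delta\max(\lambda_1^i,\delta)^{\frac1n-1}.
\end{equation}
Moreover, $\log(1+\delta^{-1}\max_Xu)\leq CL$.
\end{lem}

\begin{proof}
The first bound is trivial for $s<\delta$. If $s_k\leq s<s_{k+1}$ with $k\geq0$, then $u_k\geq s/4$ on $\{u>s\}$, and the bound follows from \eqref{eqn: Sobolev} and Proposition \ref{prop: bands}.

Let $H:=\max_Xu$. The function $u$ is $C$-Lipschitz and has a zero, so $H\leq C$. As $X$ is a Lipschitz domain, it follows that $|\{u>H/2\}|\geq H^n/C$. Comparing with the first bound gives $H\leq C\delta^{1/n}$.

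By \eqref{eqn: sandwich}, $u\geq v^i$ on $\Lag_i(\psi_1)$. If this cell is nonempty and $v^i>0$, we deduce both $v^i\leq C\delta^{1/n}$ and $\lambda_1^i\leq C(\delta/v^i)^{n/(n-1)}$. This proves the second bound.

Finally, $H\leq\max_iv^i$ by \eqref{eqn: sandwich}. Combining the estimates above gives
\[
H\leq C\delta\max(\delta,\min_i\lambda_1^i)^{\frac1n-1}\leq C\delta/\lambda_* ,
\]
which implies the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general}]
By Lemma \ref{lem: reduction} we may assume the pair is reduced. By Lemma \ref{lem: height}, at most $CL$ of the functions $u_k$ are nonzero. Proposition \ref{prop: bands} therefore gives $D_1\leq C\delta L$. Since $|\nabla u|\leq C$, we also have $D_p\leq CD_1$. The last assertion follows from \eqref{eqn: unweighted}.
\end{proof}

\section{Stability in measure for the quadratic cost}\label{sec: quadratic}

We now add the hypotheses of Theorem \ref{thm: quadratic}. After a dilation of $Y$ and a translation of $X$, we may assume that $|y_i|\leq1$ for all $i$, and that $B_r(0)\subset X$ where $r$ is the inradius of $X$. Then \eqref{eqn: normalization} holds with no change of cost. Each $\varphi_l$ is convex and piecewise affine, and $\nabla\varphi_l=T_l$ a.e.

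Consider the nonnegative measure
\[
\mathfrak m:=\Delta(\varphi_1+\varphi_2)|_{\interior(X)}+\Ha^{n-1}|_{\partial X},
\]
where $\Delta$ is the distributional Laplacian. The key point is that the integral of $u$ against $\mathfrak m$ is bounded with no logarithmic loss.

\begin{prop}\label{prop: key}
We have $\int_Xu\,d\mathfrak m\leq C\delta$.
\end{prop}

\begin{proof}
Define the bounded $BV$ vector field $Z(x):=T_1(x)+T_2(x)-\frac3rx$. If $\mathbf n$ is the outer unit normal of $X$, then $\inner x{\mathbf n}\geq r$ on $\partial X$ by convexity. So the trace of $Z$ satisfies $\inner Z{\mathbf n}\leq-1$. By the Gauss--Green formula, every Lipschitz $g\geq0$ satisfies
\begin{equation}\label{eqn: Green}
\int_Xg\,d\mathfrak m\leq-\int_X\inner{\nabla g}Z\,dx+\frac{3n}r\int_Xg\,dx .
\end{equation}

Next we claim that
\begin{equation}\label{eqn: two tests}
-\int_X\inner{\nabla u}Z\,d\mu=\int_X(|T_1|^2-|T_2|^2)\,d\mu+\frac3r\int_X\inner x{T_2-T_1}\,d\mu\leq C\delta .
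\end{equation}
For the first integral, apply \eqref{eqn: test} with $\zeta(y)=|y|^2$. For the second, take $\zeta(y):=\max_{x\in X}(\inner xy-\varphi_1(x))$, whose oscillation on $Y$ is at most $C$. We have $\inner xy\leq\varphi_1(x)+\zeta(y)$, with equality when $y=T_1(x)$. Thus $\inner x{T_2-T_1}\leq\zeta(T_2)-\zeta(T_1)$, and \eqref{eqn: test} applies again.

If $\rho$ were Lipschitz we could now take $g=\rho u$ in \eqref{eqn: Green}. Instead we regularize $\rho$ at a different scale on each band. Let $\varepsilon_k:=2^{-k/(n-1)}$. By \eqref{eqn: height} for $k\geq1$, and trivially for $k=0$,
\[
\int_Xu_k\,dx\leq s_k|\{u>s_{k-1}\}|\leq C\delta\varepsilon_k .
\]
Extend $\rho$ to $\R^n$ by composing it with the nearest point projection onto $X$, and let $\rho_k$ be its mollification at scale $\varepsilon_k$. Then
\[
\rho_{\min}\leq\rho_k\leq\rho_{\max},\qquad|\rho_k-\rho|\leq\omega(\varepsilon_k),\qquad|\nabla\rho_k|\leq C\omega(\varepsilon_k)/\varepsilon_k .
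\]
The function $g:=\sum_k\rho_ku_k$ satisfies $g\geq\rho_{\min}u$ and $\int_Xg\,dx\leq C\delta$. By Proposition \ref{prop: bands} and the Dini condition,
\[
\int_X|\nabla g-\rho\nabla u|\,dx\leq\sum_k\int_X\big(|\rho_k-\rho||\nabla u_k|+|\nabla\rho_k|u_k\big)\,dx\leq C\delta\sum_k\omega(\varepsilon_k)\leq C\delta .
\]
Since $|Z|\leq C$, the proposition follows from \eqref{eqn: Green} and \eqref{eqn: two tests}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: quadratic}]
By Lemma \ref{lem: reduction} we may assume the pair is reduced. The Gauss--Green formula and Proposition \ref{prop: key} give
\begin{equation}\label{eqn: pairing}
\Big|\int_X\inner{\nabla u}{T_l}\,dx\Big|\leq\int_Xu\,d\mathfrak m\leq C\delta,\qquad l=1,2.
\end{equation}
Since $\nabla u=T_2-T_1$, subtracting the two integrals yields $D_2\leq C\delta$. As $|\nabla u|\leq2$, the case $p\geq2$ follows.

Adding the two integrals instead yields $|\int_X(|T_2|^2-|T_1|^2)\,dx|\leq C\delta$. We integrate \eqref{eqn: 1D mass} over all chords, and use \eqref{eqn: chords} and Proposition \ref{prop: key}, to obtain
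\[
\int\!\!\int_{-1}^1w_I\,dy\,dI\leq2n\int_{\partial X}u\,d\Ha^{n-1}-\frac12\int_X(|T_2|^2-|T_1|^2)\,dx\leq C\delta .
\]
Now apply Proposition \ref{prop: energy} to the function equal to $(\delta+s)^{-1}$ for $0\leq s\leq\max_Xu$ and to $0$ elsewhere. Its integral is at most $CL$ by Lemma \ref{lem: height}. By \eqref{eqn: gradient} with $\theta=1$ and the Cauchy--Schwarz inequality,
\[
\Big(\int_X|\nabla u|\,dx\Big)^2\leq\int\!\!\int_{-1}^1\frac{|w_I'|^2}{\delta+w_I}\,dy\,dI\cdot\int\!\!\int_{-1}^1(\delta+w_I)\,dy\,dI\leq C\delta^2L .
\]
Thus $D_1\leq C\delta\sqrt L$. For $1<p<2$, H\"older's inequality gives $D_p\leq D_1^{2-p}D_2^{p-1}\leq C\delta L^{1-p/2}$. The last assertion is \eqref{eqn: unweighted} with $p=1$ and $p=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Brenier}]
Let $\pi_k$ be Borel maps of the closed unit ball into itself, each with finite range, that converge uniformly to the identity. The measures $(\pi_k)_\#\nu_1$ and $(\pi_k)_\#\nu_2$ live on a common finite set, and their mass vectors differ by at most $\delta$ in $\ell^1$. For $0\leq a\leq1$ the function $t(2+\log\frac1t)^a$ is increasing on $(0,2]$. So Theorems \ref{thm: general} and \ref{thm: quadratic} give the claimed bounds for the Brenier maps onto these discrete measures. Since $(\pi_k)_\#\nu_l\to\nu_l$ weakly, those maps converge to $T_l$ in $\mu$-measure \cite[Corollary 5.23]{Villani}. They are uniformly bounded, so the estimates pass to the limit.
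\end{proof}

\section{Optimality of the estimates}\label{sec: sharp}

In this section $c(x,y)=-\inner xy$. It suffices to treat $n=2$, since we can then multiply $X$ by $[0,1]^{n-2}$ and place $Y$ in $\R^2\times\{0\}$. We write $\lesssim$ and $\asymp$ for comparisons up to constants that are absolute, or depend only on $p$. In both examples a mass of order $\delta_0$ is relayed through about $\log(1/\delta_0)$ groups of cells of geometrically growing size.

\subsection{Nested polygons}\label{subsec: polygons}

\begin{proof}[Proof of Theorem \ref{thm: sharp} (1)]
For $p\geq2$ the lower bound on $D_p$ is attained with $Y=\{0,e_1\}$. For the other claims we translate so that $X=[-\frac12,\frac12]^2$, and identify $\R^2$ with $\mathbb C$.

\emph{Step 1: the points.} Let $K$ be a large odd integer, $m:=\lceil5\sqrt K\rceil$, and $M\in\{1,m\}$. For $0\leq k\leq K$, let $P_k$ be the regular $m$-gon with vertices
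\[
\Big(1+\frac kK\Big)e^{\mathrm i\pi(2j+k)/m},\qquad0\leq j<m,
\]
and let $h_k$ be its support function. Since $2(1-\cos\frac\pi m)\leq\frac1{2K}$, we have $0\leq(1+\frac kK)|x|-h_k(x)\leq\frac{|x|}{2K}$. Hence
\begin{equation}\label{eqn: gaps}
\frac{|x|}{2K}\leq h_k(x)-h_{k-1}(x)\leq\frac{3|x|}{2K}.
\end{equation}
For $k-1<s<k$ define the Minkowski combination $P_s:=(k-s)P_{k-1}+(s-k+1)P_k$. Its support function $h_s$ is the corresponding combination of $h_{k-1}$ and $h_k$. The normal cones at its vertices are the $2m$ sectors between consecutive angles $\pi j/m$. It follows that, for every $s\in[0,K]$, the dihedral symmetry group $\Gamma$ of $P_0$ preserves $P_s$ and acts transitively on its vertices.

Let $0=z_0<\dots<z_Q=K$ list the multiples of $1/M$ in $[0,1]\cup[2,3]\cup\dots\cup[K-1,K]$, so that $Q\geq KM/2$. Let $Y_q$ be the set of vertices of $P_{z_q}$, and $Y:=\bigcup_qY_q\subset\overline{B_2(0)}$. The sets $Y_q$ are disjoint by \eqref{eqn: gaps}.

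\emph{Step 2: the cells.} Let $\Omega_k(a)$ be the dilate of $\{h_k-h_{k-1}<1\}$ that has area $a$. By \eqref{eqn: gaps}, it contains the centered open disc of area $a/9$ and is contained in the one of area $9a$. Thus $\Omega_k(a)\subset\Omega_{k+1}(81a)$. Fix $0<t\leq250^{-K}/M$. For $1\leq q\leq Q$ and $k=\lceil z_q\rceil$, put
\[
a_q:=(2+z_q-k)\,250^{k-K-1},\qquad E_{1,q}:=\Omega_k(a_q),\qquad E_{2,q}:=\Omega_k(a_q+t).
\]
We have $250^{k-K-1}\leq a_q<a_q+t\leq3\cdot250^{k-K-1}$. Consecutive $a_q$ with the same $k$ differ by at least $t$. Therefore
\[
E_{1,1}\subset E_{2,1}\subset E_{1,2}\subset E_{2,2}\subset\dots\subset E_{2,Q}\subset X .
\]
The function $h_{z_q}-h_{z_{q-1}}$ is a positive multiple of $h_k-h_{k-1}$. So there are numbers $b_{l,q}>0$ with $E_{l,q}=\{h_{z_q}-h_{z_{q-1}}<b_{l,q}\}$. Let $\psi_l$ take the value $b_{l,1}+\dots+b_{l,q}$ on $Y_q$, and $0$ on $Y_0$. Then
\[
\varphi_l=\max_{0\leq q\leq Q}\,(h_{z_q}-b_{l,1}-\dots-b_{l,q}).
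\]
Set $E_{l,0}:=\emptyset$ and $E_{l,Q+1}:=X$. By the nesting, the $q$th term is maximal on $E_{l,q+1}\setminus E_{l,q}$. Up to a null set, this region is therefore the union of the cells of $\psi_l$ belonging to $Y_q$.

For $0<q<Q$ the region has area $a_{q+1}-a_q$ for both $l=1$ and $l=2$, and $\Gamma$ permutes its cells transitively. So $\lambda_1=\lambda_2$ on $Y_q$. In passing from $\psi_1$ to $\psi_2$, the cells of $Y_0$ grow and those of $Y_Q$ shrink, in each case by a total area $t$. Hence $\delta=2t$. On the other hand, the $Q$ sets $E_{2,q}\setminus E_{1,q}$ are disjoint and have area $t$, and
\begin{equation}\label{eqn: relay}
T_1\in Y_q,\quad T_2\in Y_{q-1}\qquad\text{a.e.\ on }E_{2,q}\setminus E_{1,q}.
\end{equation}

\emph{Step 3: the lower bounds.} Given $\delta_0$, take $t=\delta_0/2$, and let $K$ be the largest odd integer with $t\leq250^{-K}/m$. Then $K\asymp\log(1/\delta_0)$.

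Let $M=1$. Points of $Y_q$ and $Y_{q-1}$ have modulus at least $1$, and their arguments differ by at least $\pi/m$. So \eqref{eqn: relay} gives $D_p\gtrsim Ktm^{-p}\asymp tK^{1-p/2}$.

Now let $M=m$. For odd $k$, consider the closed polygonal line through the vertices of $P_{k-1}$ and $P_k$, taken in order of argument. The points of the sets $Y_q$ with $z_q\in[k-1,k]$ divide each side of this line into $M$ equal parts. Their moduli are $\asymp1$ and their arguments differ by $\gtrsim1/(mM)\asymp1/K$. Points belonging to different odd $k$ are at distance at least $\frac1{2K}$, by \eqref{eqn: gaps}. Thus $\etw\gtrsim1/K$, and \eqref{eqn: relay} gives
\[
\sum_i\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\geq2Qt\geq Kmt\gtrsim\frac{t\sqrt K}{\etw}.\qedhere
\]
\end{proof}

\subsection{A rough density}

In the second example we prescribe a flow of mass that zigzags many times through a Laguerre diagram, and then choose the density so as to realize this flow.

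\begin{proof}[Proof of Theorem \ref{thm: sharp} (2)]
\emph{Step 1: the diagram.} Let $X=[0,1]^2$, let $J\geq3$ be an integer, and let $K:=2^J$. Take $M=1$ for the first inequality and $M=K$ for the second. Let
\[
\mathcal J:=\{0,\tfrac1M,\tfrac2M,\dots,1\}\cup\{2,3,\dots,J\},
\]
and write $j^+$ for the successor of $j$ in $\mathcal J$. For $1\leq k\leq K$ and $j\in\mathcal J\setminus\{J\}$, put
\[
a_k:=16^{k-2K},\qquad\sigma_j:=2^{-j}-2^{-j^+},\qquad\tau_j:=\frac{2^{(j+j^+)/2}}K<1 .
\]
Let $\mathcal A$ be the family of the affine functions $(x^1-a_k)/K$ and $\sigma_j(x^2-\tau_jx^1)$, where $x=(x^1,x^2)$. For $0\leq k\leq K$ and $j\in\mathcal J$, let $\mathcal A_{k,j}$ consist of the functions of the first kind with index at most $k$, and those of the second kind with index less than $j$. Define $y_{k,j}$ and $\psi_1^{k,j}$ by
\[
\inner x{y_{k,j}}-\psi_1^{k,j}=\sum_{\ell\in\mathcal A_{k,j}}\ell(x),\qquad\text{so that}\qquad y_{k,j}=\Big(\frac kK-\sum_{i<j}\sigma_i\tau_i,\ 1-2^{-j}\Big).
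\]
Since $\sigma_j\tau_j\leq(j^+-j)/K$, these points lie in $[-1,1]^2$. Since $\sigma_j\gtrsim1/K$, they satisfy $\etw\gtrsim1/K$.

For each $x\in X$, the set $\{\ell\in\mathcal A\mid\ell(x)>0\}$ is one of the $\mathcal A_{k,j}$. Therefore $\varphi_1=\sum_{\ell\in\mathcal A}\ell_+$, and the cells of $\psi_1$ are the pieces into which the lines $\{\ell=0\}$ cut $X$. They form a grid, with columns $k$ separated by vertical lines and rows $j$ separated by rays from the origin. By an \emph{edge} we mean the common side $e$ of two neighboring cells. It lies in the zero set of some $\ell_e\in\mathcal A$.

\emph{Step 2: the flow.} Set $V^{k,j}:=0$ if $k\in\{0,K\}$ or $j=J$. Otherwise, for integer $j$, set
\[
V^{k,j}:=\begin{cases}8\cdot4^{-j}/a_k,&k+j\text{ even},\\ 4^{-j}/a_k,&k+j\text{ odd},\end{cases}
\]
and for $0<j<1$ set $V^{k,j}:=(1-j)V^{k,0}+jV^{k,1}$. Call an edge \emph{inner} if $V>0$ on both of its cells. Among the cells with $V>0$, the ratio $V^{k,j}/V^{k+1,j}$ lies in $[2,128]$. For integer $j$, the ratio $V^{k,j}/V^{k,j+1}$ is $32$ if $k+j$ is even and $\frac12$ if $k+j$ is odd.

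For an edge $e$ between cells $i$ and $i'$, define
\[
f_e:=\frac{\Ha^1(e)}{|\nabla\ell_e|}\,|V^i-V^{i'}| .
\]
Let $d_j:=1$ for integer $j$, and $d_j:=1/M$ otherwise. For $j<J$, the edge between $(k,j)$ and $(k+1,j)$ has length $\asymp a_{k+1}2^jd_j/K$, and $|\nabla\ell_e|=1/K$. For $0<k<K$, the edge between $(k,j)$ and $(k,j^+)$ has length $\asymp a_k$, and $|\nabla\ell_e|\asymp2^{-j}(j^+-j)$. In these two cases we find, respectively,
\begin{equation}\label{eqn: fluxes}
f_e\asymp2^{-j}d_j\qquad\text{and}\qquad f_e\asymp2^{-j}.
\end{equation}
On all remaining edges $f_e=0$. In particular,
\begin{equation}\label{eqn: leak}
\sum_{e\text{ not inner}}f_e\lesssim\sum_{j\in\mathcal J}2^{-j}d_j+K2^{-J}\lesssim1 .
\end{equation}

Now consider the following weighted paths of neighboring cells, all of which run from column $1$ to column $K-1$.
\begin{itemize}
\item For each $j\in\mathcal J\setminus\{J\}$, the straight path along row $j$, with weight $2^{-j}d_j$.
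\item For each integer $0\leq j\leq J-2$, a zigzag path with weight $2^{-j}$. In each column $k=1,\dots,K-1$, it goes from row $j$ up to row $j+1$ if $k+j$ is even, and from row $j+1$ down to row $j$ if $k+j$ is odd. If $k<K-1$, it then steps to the next column.
\end{itemize}
The total weight of the paths is $\lesssim1$. They cross only inner edges, and $V$ strictly decreases along each of them. Hence all paths through a given edge cross it in the same direction. Let $g_e$ be the total weight of the paths crossing $e$. By \eqref{eqn: fluxes}, $g_e\asymp f_e$ for every inner edge.

\emph{Step 3: the density.} Let $\eta:=A^{-K}$, where $A$ is a large absolute constant chosen below. For each edge $e$, let $U_e$ be the set of $x\in X$ at which $|\ell_e|\leq\eta$, while every other $\ell\in\mathcal A$ has $|\ell|>\eta$ and the same sign as on the relative interior of $e$. These sets are pairwise disjoint.

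If $e$ is inner, then $U_e$ lies in the strip $16^{1-2K}<x^1<16^{-K}$, and these strips are disjoint for different $J$. We may therefore define a single function $\rho$ by setting $\rho:=g_e/f_e$ on $U_e$, for all $J$ and all inner edges $e$, and $\rho:=1$ elsewhere. Then $\rho\asymp1$. We compute with $\mu=\rho\,dx$, since normalizing its mass only affects the constants.

\emph{Step 4: the perturbation.} Let $\psi_2:=\psi_1-tV$, where $0<t\max V\leq\eta$. For $x\in\Lag_i(\psi_1)$ and any index $i'$, we have
\[
\varphi_1(x)-(\inner x{y_{i'}}-\psi_1^{i'})=\sum_{\ell\in\mathcal A_i\triangle\mathcal A_{i'}}|\ell(x)| .
\]
If also $x\in\Lag_{i'}(\psi_2)$, this sum is at most $t(V^{i'}-V^i)\leq t\max V$. Thus a point where $T_1\neq T_2$ lies either in some $U_e$, or in one of the sets
\begin{equation}\label{eqn: corners}
\{|\ell|\leq t\max V,\ |\ell'|\leq\eta\},\qquad\ell,\ell'\in\mathcal A,\ \ell\neq\ell'.
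\end{equation}
Within $U_e$ only the two cells $i,i'$ adjacent to $e$ compete. Say $V^i\leq V^{i'}$. Up to a null set, the points of $U_e$ that change cells are those of $\Lag_i(\psi_1)$ with $|\ell_e|<t(V^{i'}-V^i)$, and they pass from $i$ to $i'$.

We estimate these areas, with $C$ an absolute constant independent of $A$. The family $\mathcal A$ has at most $3K$ members, their gradients have length $\gtrsim1/K$, and $\max V\leq C^K$. Any two of their zero lines and the sides of $X$ either meet at an angle $\gtrsim K^{-2}$, or are parallel at distance at least $16^{-2K}$. So for large $A$ each set \eqref{eqn: corners} is empty or has area at most $C^K\eta t$. The part of $U_e$ that changes cells is a strip of width $t|V^i-V^{i'}|/|\nabla\ell_e|$. Its sections parallel to $e$ have length $\Ha^1(e)+O(C^K\eta)$, so its area is $tf_e+O(C^K\eta t)$.

There are $O(K^2)$ error terms in all. Fix $A$ so large that their sum, multiplied by $\sup\rho$, is at most $t$. Up to this total error, the $\mu$-mass crossing an inner edge $e$ is $tg_e$, and it moves against the direction of the paths. By \eqref{eqn: leak}, the mass crossing all other edges is $\lesssim t$. Each path contributes to the mass balance only at its two ends. Hence $\delta\leq C_0t$ for an absolute constant $C_0$.

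On the other hand, $g_e=1$ for each of the $M(K-1)$ edges between $(k,j)$ and $(k,j^+)$ with $0<k<K$ and $j<1$. So a mass $\gtrsim MKt$ crosses these edges. If $M=1$, then $|T_1-T_2|\geq\frac12$ on this mass, and $D_p\gtrsim Kt$. If $M=K$, then
\[
\sum_i\Delta_\mu(\Lag_i(\psi_1),\Lag_i(\psi_2))\gtrsim K^2t\gtrsim\frac{Kt}{\etw}.
\]
Given $\delta_0$, take $t=\delta_0/C_0$ and the largest $K=2^J$ with $t\max V\leq A^{-K}$. Then $K\asymp\log(1/\delta_0)$, which finishes the proof.
\end{proof}

\begin{rmk}
For fixed $\psi_1,\psi_2$, both $\delta$ and $D_p$ depend continuously on $\rho\in L^1(X)$. So for each $\delta_0$ the density above can be replaced by a smooth one with comparable bounds. The constant in Theorem \ref{thm: quadratic} must therefore depend on the regularity of $\rho$. Note also that when $M=K$ we have $N\asymp K^2$. The factor $N$ in \eqref{eqn: BK} is thus attained, up to a constant, even by planar points with separation of order $N^{-1/2}$.
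\end{rmk}

\section{Stability of dual vectors and in Hausdorff distance}\label{sec: Hausdorff}

In this last section we return to a general cost and a nondegenerate $\mu$.

\begin{proof}[Proof of Corollary \ref{cor: Hausdorff}]
Normalize $\psi_2$ and define $\psi_0$ as in Lemma \ref{lem: reduction}. For each $i$ we have $|v^i|=\psi_l^i-\psi_0^i$ for $l=1$ or $l=2$. Apply \eqref{eqn: height} to the reduced pair $(\psi_l,\psi_0)$. Since $\max(\lambda_1^i,\lambda_2^i,\delta)\leq2\max(\lambda_l^i,\delta)$, we obtain (1). In particular, $\norm v_\infty\leq C\delta\lambda_*^{1/n-1}$.

For (2), write $\bar\lambda:=\max(\lambda_1^i,\lambda_2^i)$, and work in the coordinates given by $\exp_i^c$. In these coordinates both $i$th cells are convex. By Theorem \ref{thm: constant}, their intersection has $\mu$-measure at least $\bar\lambda-\delta/2\geq\bar\lambda/2$. A convex set $E$ of diameter at most $d$ contains a ball whose radius is a dimensional constant times $|E|/d^{n-1}$ \cite[Lemma 5.3]{BK}. So the intersection contains a ball $B_r(z_*)$ with $r\geq\bar\lambda/C$.

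For $k\neq i$ let
\[
f_k(z):=c(\exp_i^c(z),y_i)-c(\exp_i^c(z),y_k)+\psi_2^i-\psi_2^k .
\]
Then $|\nabla f_k|\geq\etw/C$, and the $i$th cell of $\psi_2$ is $\bigcap_k\{f_k\leq0\}$. Take $z_0$ in the $i$th cell of $\psi_1$, so that $f_k(z_0)\leq2\norm v_\infty$, and let $z_t:=(1-t)z_0+tz_*$ for $0\leq t\leq1$.

Whenever $f_k(z_t)>0$, the convex set $\{f_k\leq f_k(z_t)\}$ contains $B_r(z_*)$. Hence $\inner{\nabla f_k(z_t)}{z-z_t}\leq0$ for all $z\in B_r(z_*)$, which gives
\[
(1-t)\frac d{dt}f_k(z_t)=\inner{\nabla f_k(z_t)}{z_*-z_t}\leq-r|\nabla f_k(z_t)|\leq-\frac{\bar\lambda\etw}C .
\]
Thus $f_k(z_t)$ decreases at rate at least $\bar\lambda\etw/C$ while it is positive. At $t=\min(1,2C\norm v_\infty/(\bar\lambda\etw))$, the point $z_t$ therefore lies in the $i$th cell of $\psi_2$, and $|z_t-z_0|\leq Ct$. Exchanging $\psi_1$ and $\psi_2$ and returning to the original coordinates, we get
\[
d_\Ha(\Lag_i(\psi_1),\Lag_i(\psi_2))\leq\frac{C\norm v_\infty}{\bar\lambda\etw}.
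\]
Together with the bound on $\norm v_\infty$, this proves (2).
\end{proof}

\end{document}
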